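\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\se}{\mathsf e}
\newcommand{\spp}{\mathsf p}
\newcommand{\sll}{\mathsf l}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
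\newcommand{\im}{\operatorname{Im}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1)}}

\title{On Soliton Resolution for the Klein-Gordon Equation\\ Coupled to Several Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ extended relativistic particles with charges of one sign, coupled to the Klein-Gordon field in $\R^d$, $d\ge3$. The charge density is radially decreasing and satisfies the Wiener condition. Neither the charges nor the initial data are assumed small. We prove that in every finite energy solution the particles split into clusters. The particles of each cluster fuse, while the clusters move apart and have asymptotic velocities. The field becomes a sum of solitons, one for each cluster, and a free wave. For $d\ge5$ the remainder tends to zero in the energy norm. For $d=3,4$ it tends to zero in $W^{1,p}\oplus L^p$ for all $p>2$, and in the energy norm outside arbitrarily narrow cones around the trajectories. The main step is a Liouville theorem: a solution which does not radiate is a single soliton. Its proof uses analytic continuation on the complex mass shell, which shows that radiationless trajectories are algebraic curves.
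\end{abstract}

\section{Introduction}

Particles coupled to a wave field radiate when their motion is not uniform. One expects that, after a long time, this leaves only traveling waves and free radiation. For translation invariant Hamiltonian equations this expectation is the soliton resolution conjecture: a finite energy solution should split into {\it several} solitons and a dispersive wave, see \cite{KK,Tao}. Such asymptotics are known for a number of integrable equations, and for some energy critical wave equations, see e.g.\ \cite{DKM}. For nonintegrable equations with a massive field, the evidence surveyed in \cite{KK} is mainly numerical or perturbative.

We study this problem for a real Klein-Gordon field in $\R^d$, $d\ge3$, and $N\ge1$ particles with masses $M_j>0$ and charges $e_j>0$:
\begin{equation}\label{sys}
\begin{aligned}
\dot\psi&=\pi,&\qquad \dot\pi&=\Delta\psi-m^2\psi-\sum_j e_j\rho(x-q_j),\\
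\dot q_j&=p_j/\sqrt{M_j^2+p_j^2},&\qquad \dot p_j&=e_j\int\psi(x,t)\na\rho(x-q_j)\,dx .
\end{aligned}
\end{equation}
Here $m>0$, and the particles may be identical. For $N=1$ and $d=3$ this is the system of Imaikin, Komech and Vainberg \cite{IKV}. The energy and the momentum are
\begin{equation}\label{ham}
\begin{aligned}
\cH&=\frac12\int(\pi^2+|\na\psi|^2+m^2\psi^2)dx+\sum_j\Big(\sqrt{M_j^2+p_j^2}+e_j\int\psi\,\rho(x-q_j)dx\Big),\\
\cP&=\sum_jp_j-\int\pi\na\psi\,dx .
\end{aligned}
\end{equation}
Any set $I$ of particles placed at one point forms a soliton, which can travel with any velocity $|v|<1$. Its field is $e_IF_v(x-vt-a)$, where $e_I$ is the total charge and the profile $F_v$ is given by (\ref{Fv}) below.

Our main result states that for {\it every} finite energy solution the particles split into clusters $I$ such that
\begin{equation}\label{intro}
(\psi(x,t),\pi(x,t))\sim\sum_Ie_IF_{\dot X_I(t)}(x-X_I(t))+W_0(t)\Psi_+,\qquad t\to+\infty .
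\end{equation}
Here $W_0(t)$ is the free Klein-Gordon group. All particles of the cluster $I$ approach the point $X_I(t)$. The distances between the clusters tend to infinity, $\ddot X_I\to0$, and $X_I(t)/t$ converges. We assume that
\begin{equation}\label{ro}
\rho\in C_0^\infty(\R^d),\qquad \rho(x)=\rho_1(|x|)\not\equiv0,\qquad \rho_1'\le0,
\end{equation}
and that the Wiener condition holds at least at high frequencies: for some $k_*\ge0$,
\begin{equation}\label{W}
\hat\rho(k)\ne0\quad\mbox{for }|k|>k_* .
\end{equation}
If $\rho_0$ satisfies (\ref{ro}), then $\rho(x)=\int_1^2(\rho_0*\rho_0)(sx)\,ds$ satisfies both conditions, with $\hat\rho>0$ everywhere.

The earlier results closest to ours fall into three groups.

\smallskip\noindent
A. {\it One particle, arbitrary data.} For $m=0$, Komech and Spohn \cite{KS} proved attraction to solitons in local energy seminorms under the Wiener condition. Asymptotics in the global energy norm were obtained for small $\rho$, in \cite{IKS} for $m=0$ and in \cite{IKM} for $m>0$.

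\smallskip\noindent
B. {\it One particle, large $\rho$, $m>0$.} In \cite{IKV} the asymptotics are proved under the Wiener condition, with rates of convergence, for initial data close to a soliton in a weighted norm.

\smallskip\noindent
C. {\it General equations, large data.} Tao \cite{Tao} showed that bounded solutions of a class of nonlinear Schr\"odinger equations in dimensions $d\ge5$ split into a free wave and a part which is compact modulo translations of its components. Soffer and Wu \cite{SW} split solutions of Klein-Gordon type equations into a free wave and a weakly localized part. These results do not identify the nonradiating part with solitons.

\smallskip
We know of no earlier description of all solutions of (\ref{sys}) for $N\ge2$. There are three obstacles. First, for $m>0$ a slow oscillation radiates only through its high harmonics, so the radiated energy gives no direct bound for the acceleration. Second, the waves emitted by different particles can cancel exactly (Remark \ref{rhyp}). Third, the solitons have internal modes. For identical particles the relative displacements are not coupled to the field in the linear approximation. Hence the linear decay on which \cite{IKV} rests fails, even near a soliton.

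Our proof uses no linearization. It consists of four steps.

\smallskip
I. We pass to omega-limit trajectories, a method due to Komech, see \cite{KK}. They turn out to be {\it radiationless}: their retarded and advanced fields coincide.

\smallskip
II. We prove that a radiationless solution is a single soliton. This is the central step. The absence of radiation is a condition on the real mass shell. We continue it to the straight lines contained in the complex mass shell, and deduce that the trajectories are algebraic curves. This conclusion resembles the converse of Abel's theorem \cite{Gri}. The equations of motion then exclude all such curves except a single straight line.

\smallskip
III. We prove the existence of asymptotic velocities by virial identities with convex functions of $x/t$ which are flattened near the particles. The idea comes from the work of Graf \cite{Graf} and Derezi\'nski \cite{Der} on the $N$-body problem. The system (\ref{sys}) is neither Galilean nor Lorentz invariant, so a correction term is needed.

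\smallskip
IV. We estimate the remainder in (\ref{intro}). As in \cite{Tao}, the free wave is defined by a weak limit, and the energy norm is treated by the double Duhamel argument.

\begin{remark}
For $d\ge5$ the resolution is complete: the remainder tends to zero in the energy norm, and the velocities converge. For $d=3,4$ we prove these two statements only under an additional condition on the trajectories. In general we do not exclude that some energy stays in the regions $|x-X_I(t)|=o(t)$ while its amplitude tends to zero, and we obtain the convergence of the velocities only in the mean. All other statements are unconditional for $d\ge3$. No rates of convergence are claimed.
\end{remark}

The main result is stated in Section 2. Section 3 introduces the radiationless solutions and states the Liouville theorem. Taking this theorem for granted, we prove the main result in Sections 3--6. The Liouville theorem is proved in Sections 7--9. Appendices A and B contain the computations concerning the solitons.

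\section{Main Results}

\subsection{Existence of Dynamics}

For a pair of functions $G=(G_1,G_2)$ we set
$$
\se[G]=\tfrac12(G_2^2+|\na G_1|^2+m^2G_1^2),\qquad \spp[G]=-G_2\na G_1 .
$$
Let $\cF=H^1(\R^d)\oplus L^2(\R^d)$, with the norm $\|G\|^2=2\int\se[G]dx$ and the corresponding scalar product $\langle\cdot,\cdot\rangle$. The phase space is $\cE=\cF\oplus\R^{2dN}$. Put $F=(\psi,\pi)$ and $\varrho_j=e_j\rho(x-q_j(t))$. The field equations read
\begin{equation}\label{field}
\dot F=A_0F+\sum_jJ_j,\qquad A_0G=(G_2,(\Delta-m^2)G_1),\qquad J_j=(0,-\varrho_j).
\end{equation}
The group $W_0(t)=e^{tA_0}$ is unitary in $\cF$. We use the standard decay estimate \cite[Section 7.2]{Hor}
\begin{equation}\label{disp}
\sup_x|\pa_x^\alpha W_0(t)G|\le C_\alpha(1+|t|)^{-d/2}.
\end{equation}
It holds uniformly for $G$ in a bounded subset of the Schwartz space, and for all translates of such $G$. By density, it implies that
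\begin{equation}\label{locdec}
\sup_y\int_{|x-y|<1}\se[W_0(t)\Psi]\,dx\to0,\qquad t\to\infty,\qquad\Psi\in\cF .
\end{equation}

\begin{pro}\label{ex}
For every $Y_0\in\cE$ the system (\ref{sys}) has a unique solution $Y\in C(\R,\cE)$ with $Y(0)=Y_0$. The quantities $\cH$ and $\cP$ are conserved, and
\begin{equation}\label{apr}
\|F(t)\|+|p_j(t)|+|\ddot q_j(t)|+|\dddot q_j(t)|\le C,\qquad|\dot q_j(t)|\le\ov v<1 .
\end{equation}
\end{pro}

The proof is the same as for one particle \cite{IKM}. The coupling terms are locally Lipschitz on $\cE$, which gives local solutions. The inequality $|\int\psi\sum\varrho_jdx|\le\frac14\|F\|^2+C$ and the conservation of energy bound $F$ and $p_j$. The bounds for $\dot p_j$ and $\ddot p_j$ then follow from the equations.

\subsection{Solitons and Main Result}

For $|v|<1$ let $\Lambda_v=-\Delta+m^2+(v\cdot\na)^2$. Its symbol is $\Lambda_v(k)=k^2+m^2-(kv)^2$. Define
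\begin{equation}\label{Fv}
F_v=(\psi_v,-v\cdot\na\psi_v),\qquad\psi_v=-\Lambda_v^{-1}\rho,\qquad U_v=\rho*\Lambda_v^{-1}\rho .
\end{equation}
These are Schwartz functions depending smoothly on $v$, and
\begin{equation}\label{stat}
(A_0+v\cdot\na)F_v=(0,\rho).
\end{equation}
The field $e_iF_v(x-q_i)$ acts on the $j$-th particle with the force $e_ie_j\na U_v(q_j-q_i)$.

\begin{definition}
For a nonempty set $I$ of particles put $M_I=\sum_IM_j$ and $e_I=\sum_Ie_j$. A soliton of $I$ is the following solution of the system (\ref{sys}) formed by these particles:
$$
F=e_IF_v(x-vt-a),\qquad q_j=vt+a,\qquad p_j=M_jv/\sqrt{1-v^2},\qquad j\in I .
$$
Its energy and momentum are denoted by $E_I(v)$ and $P_I(v)$.
\end{definition}

The next two lemmas are proved in Appendices A and B.

\begin{lemma}\label{lE}
Let $L_I(v)=-M_I\sqrt{1-v^2}+\frac12e_I^2U_v(0)$.

i) $L_I$ is radial, $L_I''\ge M_I\Id$, $P_I=\na L_I$, and $E_I=v\cdot P_I-L_I$. Hence $\na E_I=L_I''v$.

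ii) Let $\cH_I,\cP_I$ be the functionals (\ref{ham}) for the particles of $I$. For all states and all $|v|<1$,
\begin{equation}\label{coer}
\cH_I-v\cdot\cP_I+L_I(v)\ge\frac12\sum_{j\in I}M_j|\dot q_j-v|^2 .
\end{equation}

iii) For $|u|,|\xi|<1$,
\begin{equation}\label{mono}
\big[P_I(u)-P_I(\xi)-(E_I(u)-E_I(\xi))\xi\big]\cdot(u-\xi)\ge M_I(1-|\xi|)|u-\xi|^2 .
\end{equation}
\end{lemma}

\begin{lemma}\label{lU}
i) $U_v$ is even, $x\cdot\na U_v(x)<0$ for $x\ne0$, and $U_v''(0)$ is negative definite.

ii) For $v\ne v'$ the function $U_{v,v'}(x)=\int_\R U_v(x+t(v-v'))dt$ is even, and $U_{v,v'}=U_{v',v}$. Moreover, $x\cdot\na U_{v,v'}(x)\le0$, with equality only if $x$ is a multiple of $v-v'$.
\end{lemma}

\begin{theorem}\label{main}
Let $d\ge3$, let (\ref{ro}) and (\ref{W}) hold, and let $Y_0\in\cE$ be arbitrary. Then there exist a partition of $\{1,\dots,N\}$ into clusters $I$, vectors $v_I$ with $|v_I|<1$, and $\Psi_+\in\cF$, such that the following holds as $t\to+\infty$.

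i) $\ddot q_j\to0$ for all $j$. If $i$ and $j$ belong to one cluster, then $q_i-q_j\to0$ and $\dot q_i-\dot q_j\to0$. Otherwise $|q_i-q_j|\to\infty$.

ii) For $j\in I$,
\begin{equation}\label{vel}
\frac{q_j(t)}t\to v_I,\qquad\frac1t\int_0^t|\dot q_j(s)-v_I|^2ds\to0 .
\end{equation}

iii) Let $X_I(t)$ be the trajectory of any particle of $I$. Then
\begin{equation}\label{res}
F(t)=\sum_Ie_IF_{\dot X_I(t)}(\cdot-X_I(t))+W_0(t)\Psi_++r_+(t),
\end{equation}
where, for all $2<p\le\infty$ and $\ve>0$,
\begin{equation}\label{rem}
\|r_+(t)\|_{W^{1,p}\oplus L^p}\to0,\qquad\int_{\min_I|x-v_It|>\ve t}\se[r_+(t)]\,dx\to0 .
\end{equation}

iv) Let $d\ge5$. Then $\dot q_j\to v_I$ for $j\in I$, and
\begin{equation}\label{full}
\Big\|F(t)-\sum_Ie_IF_{v_I}(\cdot-X_I(t))-W_0(t)\Psi_+\Big\|\to0 .
\end{equation}
The same is true for $d=3,4$ if all $q_j$ are bounded on $[0,\infty)$, or if all $\ddot q_j$ belong to $L^p(0,\infty)$ for some $1\le p<4$.
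\end{theorem}

Different clusters may have equal velocities $v_I$. By time reversal, the theorem also holds for $t\to-\infty$, with another partition and a scattering state $\Psi_-$.

\begin{remarks}
i) Let $e=\sum e_j$ and $e_0=\min e_j$. For $N\ge2$, all particles fuse into one soliton on the nonempty open set of data where
$$
\cH<\sum_jM_j-\tfrac12U_0(0)\big(e_0^2+(e-e_0)^2\big).
$$
Indeed, (\ref{Qas}) below with $\phi=1$ gives $\cH\ge\sum_IE_I(0)=\sum_jM_j-\frac12U_0(0)\sum_Ie_I^2$.

ii) Suppose in addition that the data are invariant under $x\mapsto-x$, which exchanges pairs of identical particles. Then all $q_j\to0$, so (\ref{full}) holds for such data in dimension three as well.
\end{remarks}

\section{Dispersive Wave and Omega-Limit Trajectories}

Let $q_j\in C^2(\R)$ be any curve with $\sup|\dot q_j|<1$ and with bounded $\ddot q_j$. Its advanced and retarded fields are
$$
F_j^\pm(t)=\int_{\pm\infty}^tW_0(t-s)J_j(s)\,ds .
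$$
By (\ref{disp}), the integrals converge uniformly in $x$, together with all $x$-derivatives. Put
$$
S_j(t)=e_jF_{\dot q_j}(\cdot-q_j),\qquad R_j(t)=e_j(\ddot q_j\cdot\na_v)F_v(\cdot-q_j)\big|_{v=\dot q_j}.
$$
By (\ref{stat}), $\dot S_j=A_0S_j+J_j+R_j$. Integrating the $s$-derivative of $W_0(t-s)S_j(s)$ over $[t,\infty)$, we get
\begin{equation}\label{adv}
F_j^+(t)=S_j(t)+\int_t^\infty W_0(t-s)R_j(s)\,ds .
\end{equation}
Now fix a solution of (\ref{sys}). We write $J,S,R$ for the sums of $J_j,S_j,R_j$ over $j$.

\begin{lemma}\label{lPsi}
The weak limit $\Psi_+$ of $W_0(-t)F(t)$ as $t\to+\infty$ exists in $\cF$, and
\begin{equation}\label{two}
F(t)=W_0(t)\Psi_++\sum_jF_j^+(t)=W_0(t)F(0)+\int_0^tW_0(t-s)J(s)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
For Schwartz $G$ we have $\frac d{dt}\langle F(t),W_0(t)G\rangle=\langle J(t),W_0(t)G\rangle=O(t^{-d/2})$, which is integrable. Since $F(t)$ is bounded in $\cF$, the weak limit exists. Integration over $[t,\infty)$ and over $[0,t]$ gives (\ref{two}).
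\end{proof}

Set $Z=F-S$ and $r=Z-W_0(t)\Psi_+$. These functions are bounded in $\cF$, and
\begin{equation}\label{r}
\dot r=A_0r-R,\qquad r(t)=\int_t^\infty W_0(t-s)R(s)\,ds,\qquad W_0(-t)r(t)\rightharpoonup0 .
\end{equation}

\begin{definition}
Let $\cN$ be a nonempty set of particles. A radiationless solution is a family of curves $q_j(t)$, $j\in\cN$, $t\in\R$, of the class described above, with two properties: $\sum_\cN F_j^+=\sum_\cN F_j^-$, and the particle equations in (\ref{sys}) hold with this field.
\end{definition}

The following Liouville theorem is proved in Sections 7--9.

\begin{theorem}\label{liou}
Let (\ref{ro}) and (\ref{W}) hold. Then every radiationless solution is a single soliton: $q_j(t)=vt+a$, with the same $v$ and $a$ for all $j\in\cN$.
\end{theorem}

Lemma \ref{lPsi} and its analogue for $t\to-\infty$ give at once the following consequence.

\begin{cor}
A solution with $\Psi_+=\Psi_-=0$ is a single soliton. In particular, there are no collisions of solitons free of radiation.
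\end{cor}

\begin{pro}\label{pfus}
Statement i) of Theorem \ref{main} holds. Moreover, $\|R(t)\|\to0$, $r(t)\to0$ in $W^{1,p}\oplus L^p$ for $2<p\le\infty$, and
\begin{equation}\label{Zloc}
\sup_y\int_{|x-y|<1}\se[Z(t)]\,dx\to0 .
\end{equation}
\end{pro}

\begin{proof}
Fix $i$ and a sequence $t_n\to\infty$. After passing to a subsequence, each difference $q_j(t_n)-q_i(t_n)$ either converges or tends to infinity. Let $\cN$ be the set of $j$ for which it converges. By (\ref{apr}) we may assume that
$$
q_j(t_n+t)-q_i(t_n)\to q_j^*(t)\quad\mbox{in }C^2_{\rm loc}(\R),\qquad j\in\cN .
$$
Consider $F(x+q_i(t_n),t_n+t)$ and both representations (\ref{two}). The free waves tend to zero locally by (\ref{locdec}). In the integrals we pass to the limit by (\ref{disp}) and dominated convergence. The particles $j\notin\cN$ do not contribute, because $W_0(\tau)(0,\rho)$ vanishes at spatial infinity for each $\tau$. Thus the limit field is both the advanced and the retarded field of the curves $q_j^*$. The particle equations pass to the limit, so these curves form a radiationless solution.

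By Theorem \ref{liou}, $\ddot q_i(t_n)\to0$, and for $j\in\cN$ the differences $q_j-q_i$ and $\dot q_j-\dot q_i$ tend to zero along $t_n$. Hence $\ddot q_i\to0$, and the continuous function $|q_i-q_j|$ has no limit points in $(0,\infty)$ as $t\to\infty$. It therefore tends to $0$ or to $\infty$. This proves i).

Now (\ref{r}) and (\ref{disp}) show that $r(t)\to0$ in $W^{1,\infty}\oplus L^\infty$. Interpolation with the bound in $\cF$ gives all $p>2$. Finally, (\ref{Zloc}) follows from (\ref{locdec}).
\end{proof}

From now on $I$ runs over the clusters, $u_I=\dot X_I$, and $\xi_I=X_I/t$. By i), the difference $r_+-r$ tends to zero in $\cF$ and in all spaces $W^{1,p}\oplus L^p$, $p\ge2$. So the first relation in (\ref{rem}) is proved, and it suffices to prove the other statements for $r$.

\section{Virial Identities}

Let $t\ge1$ and $\xi=x/t$. We call $\phi\in C^\infty(\R^d)$ admissible if $\phi(\xi)=c_1|\xi|+c_2$ for large $|\xi|$. Put $\Phi(t,x)=t\phi(x/t)$. Then
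$$
\Phi_t=\phi-\xi\cdot\na\phi,\qquad\na\Phi=\na\phi,\qquad\pa_{t,x}^\alpha\Phi=O(t^{1-|\alpha|}),\quad|\alpha|\ge1 .
$$
Write $\cD G=\na G_1+\xi G_2$, $\sll[G]=G_2^2-\se[G]$, and $\Box=\pa_t^2-\Delta$. Define
\begin{align*}
B_\phi(t)[G]&=\int\Big(\Phi_t\,\se[G]+\na\Phi\cdot\spp[G]+\tfrac12G_1G_2\,\Box\Phi\Big)dx,\\
Q_\phi(t)&=B_\phi(t)[F(t)]+\sum_j\big(H_j\Phi_t(t,q_j)+p_j\cdot\na\Phi(t,q_j)\big),
\end{align*}
where $H_j=\sqrt{M_j^2+p_j^2}+\int\varrho_j\psi\,dx$. The function $Q_\phi$ is bounded.

\begin{lemma}\label{lvir}
We have
\begin{equation}\label{vir}
\dot Q_\phi=\frac1t\int\phi''(\xi)\cD F\cdot\cD F\,dx+\sum_jK_j+O(t^{-2}),
\end{equation}
where
\begin{align*}
K_j={}&\int\varrho_j\Big[(\na\Phi-\na\Phi(t,q_j))\cdot\na\psi-(\Phi_t-\Phi_t(t,q_j))\pi-\tfrac12\psi\,\Box\Phi\Big]dx\\
&+\frac1t\Big(p_j-H_j\frac{q_j}t\Big)\cdot\phi''\Big(\frac{q_j}t\Big)\Big(\dot q_j-\frac{q_j}t\Big).
\end{align*}
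In particular, $K_j=0$ if $\phi$ is affine on a ball which contains all points $x/t$ with $x\in\operatorname{supp}\varrho_j$. For a free wave $G(t)=W_0(t)G(0)$,
\begin{equation}\label{virf}
\frac d{dt}B_\phi[G]=\frac1t\int\phi''(\xi)\cD G\cdot\cD G\,dx+O(t^{-2})\|G\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We may compute with smooth fields, approximating $F(0)$ while keeping the sources fixed. With $\varrho=\sum\varrho_j$, the equations give
\begin{gather*}
\pa_t\se+\na\cdot\spp=-\varrho\pi,\qquad
\pa_t\spp_k+\sum_l\pa_l(\pa_k\psi\,\pa_l\psi+\delta_{kl}\sll)=\varrho\,\pa_k\psi,\\
\pa_t(\psi\pi)-\na\cdot(\psi\na\psi)=2\sll-\varrho\psi,\qquad
\dot H_j=\int\varrho_j\pi\,dx,\qquad\dot p_j=-\int\varrho_j\na\psi\,dx .
\end{gather*}
Also $t\Phi_{tt}=\xi\cdot\phi''\xi$, $t\na\Phi_t=-\phi''\xi$, and $t\na^2\Phi=\phi''$. Integrate by parts. Apart from the sources, the first two terms of $B_\phi$ produce $t^{-1}\phi''\cD F\cdot\cD F-\sll\,\Box\Phi$. The third term produces $\sll\,\Box\Phi$ and terms with third derivatives of $\Phi$. The source terms and the particle terms add up to $\sum K_j$.
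\end{proof}

\begin{lemma}\label{las}
As $t\to\infty$,
\begin{align}
Q_\phi&=B_\phi[Z]+\sum_I\Big(\big(\phi(\xi_I)-\xi_I\cdot\na\phi(\xi_I)\big)E_I(u_I)+\na\phi(\xi_I)\cdot P_I(u_I)\Big)+o(1),\label{Qas}\\
t\dot Q_\phi&=\int\phi''\cD Z\cdot\cD Z\,dx+\sum_I\big(P_I(u_I)-E_I(u_I)\xi_I\big)\cdot\phi''(\xi_I)(u_I-\xi_I)+o(1).\label{dQas}
\end{align}
\end{lemma}

\begin{proof}
By the definition and by (\ref{vir}), $Q_\phi$ and $t\dot Q_\phi$ are, up to $O(1/t)$, explicit functionals of the state with bounded coefficients. Substitute $F=S+Z$. The terms containing $Z$ together with $S$ or $\varrho_j$ tend to zero by (\ref{Zloc}). The terms containing two different clusters tend to zero by Theorem \ref{main} i). By the same statement, each cluster can be replaced by the exact soliton with position $X_I(t)$ and velocity $u_I(t)$.

So it suffices to check both formulas for one exact soliton, with $Z=0$. In this case $Q_\phi$ differs from $E_I\Phi_t(t,X_I)+P_I\cdot\na\Phi(t,X_I)$ by integrals of time independent Schwartz functions of $y$ against $\pa\Phi(t,X_I+y)-\pa\Phi(t,X_I)$ and $\Box\Phi(t,X_I+y)$. These integrals are $O(t^{-1})$ and their time derivatives are $O(t^{-2})$, uniformly in the position and in the velocity $|u_I|\le\ov v$. Differentiating the main term gives (\ref{dQas}).
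\end{proof}

Fix a convex admissible $\phi_0$ such that $\phi_0=\xi^2/2$ for $|\xi|\le1$. By (\ref{virf}), every free wave satisfies
\begin{equation}\label{propf}
\int_1^\infty\frac{dt}t\int_{|x|<t}|\cD G|^2dx\le C\|G\|^2 .
\end{equation}
The vector field $E_I(\xi)\xi-P_I(\xi)$ is radial, so it equals $\na g_I$ for a smooth function $g_I$ on the unit ball. For large $t$ we have $|\xi_I|\le(1+\ov v)/2$, and we set
$$
\cQ(t)=Q_{\phi_0}(t)+\sum_Ig_I(\xi_I(t)),\qquad D(t)=\sum_I|u_I-\xi_I|^2+\int_{|x|<t}|\cD Z|^2dx .
$$
The function $\cQ$ is bounded. Since $t\dot\xi_I=u_I-\xi_I$, (\ref{dQas}) and (\ref{mono}) give
\begin{equation}\label{A}
t\dot\cQ\ge cD-o(1),\qquad t\to\infty,
\end{equation}
with $c>0$. Also, by the Cauchy-Schwarz inequality,
\begin{equation}\label{osc}
|\xi_I(t_2)-\xi_I(t_1)|^2\le\log\frac{t_2}{t_1}\int_{t_1}^{t_2}D\,\frac{dt}t .
\end{equation}

\section{Asymptotic Velocities}

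The error in (\ref{A}) need not be integrable against $dt/t$, so $\cQ$ is almost monotone only on intervals of bounded logarithmic length. We compare $\cQ$ with a functional which is almost monotone on much longer intervals. For a function $f(t)$ we write $\ov f(T)=\int_1^2f(T\tau)d\tau$.

\begin{pro}\label{pvel}
The limits $v_I=\lim\xi_I(t)$ exist, and $\ov D(T)\to0$ as $T\to\infty$. Hence (\ref{vel}) holds.
\end{pro}

\begin{proof}
\step{i} Let $\cQ^*=\limsup\cQ(t)$, and choose $T_n\to\infty$ with $\cQ(T_n)\to\cQ^*$. By (\ref{A}), for every fixed $\lambda>1$,
\begin{equation}\label{start}
\sup_{[T_n,\lambda T_n]}|\cQ-\cQ^*|\to0,\qquad\int_{T_n}^{\lambda T_n}D\,\frac{dt}t\to0 .
\end{equation}
Passing to a subsequence, we may assume that $\xi_I(T_n)$ converges to some $v_I$ with $|v_I|\le\ov v$. We may also assume that there is a finite measure $\nu$ such that
$$
\ov{\textstyle\int h(x/t)\,\se[Z]\,dx}\,(T_n)\to\int h\,d\nu
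$$
for all continuous $h$ with compact support.

\step{ii} Fix $\theta\in C_0^\infty(\R^d)$ such that $\theta\ge0$, $\theta''\le\Id$, and $\theta=\xi^2/2$ for $|\xi|\le2$. One can take $\theta=\frac12\xi^2\beta(\log|\xi|)$, where $\beta$ decreases from $1$ to $0$, equals $1$ on $(-\infty,1]$, and satisfies $\beta+\frac12\beta''\le1$. For small $\delta>0$ put
\begin{equation}\label{chi}
\chi(\xi)=\sum_v\delta^2\theta\Big(\frac{\xi-v}\delta\Big),\qquad\tilde\phi=\phi_0-\chi,
\end{equation}
where $v$ runs over the distinct values of $v_I$. The summands have disjoint supports inside the unit ball. Hence $\tilde\phi$ is convex, and it is affine on each ball $|\xi-v_I|\le2\delta$. Since $\chi(v_I)=0$ and $\nu$ is finite,
$$
\ve:=\delta+\delta^{-2}\int\chi\,d\nu\le\delta+C\nu\{0<\min_I|\xi-v_I|\le C\delta\}\to0,\qquad\delta\to0 .
$$
Here and in the rest of the proof, the constants $c$ and $C$ do not depend on $\delta$. The symbol $o(1)$ refers to $n\to\infty$ at fixed $\delta$, uniformly in times $\ge T_n$.

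Let $s_n\in(T_n,\infty]$ be the exit time at which $\max_I|\xi_I-v_I|$ first reaches $\delta$. By (\ref{start}) and (\ref{osc}), $s_n/T_n\to\infty$. Put $\tilde Q=Q_{\tilde\phi}+\sum_Ig_I(v_I)$. For large $n$, all $K_j$ in the identity (\ref{vir}) for $\tilde\phi$ vanish on $[T_n,s_n)$. Therefore
\begin{equation}\label{B}
\tilde Q(t_2)\ge\tilde Q(t_1)-o(1),\qquad T_n\le t_1\le t_2<s_n .
\end{equation}

\step{iii} We compute $\cQ-\tilde Q$ on $[T_n,s_n)$ by (\ref{Qas}) with $\phi=\chi$. Replacing $u_I$ by $\xi_I$ at the cost $O(\delta|u_I-\xi_I|)$, we find that the cluster $I$ contributes $\Gamma_I(\xi_I)$, where
$$
\Gamma_I(\xi)=(\xi-v_I)\cdot P_I(\xi)-\tfrac12(\xi^2-v_I^2)E_I(\xi)+g_I(\xi)-g_I(v_I).
$$
By Lemma \ref{lE} i) and the definition of $g_I$,
$$
\na\Gamma_I=L_I''(\xi)\big[\xi-v_I-\tfrac12(\xi^2-v_I^2)\xi\big].
$$
So $\Gamma_I$ and its gradient vanish at $v_I$, and the Hessian at this point is $L_I''(v_I)(\Id-v_I\otimes v_I)$. The two factors are positive definite, and they commute because $L_I$ is radial. Hence $\Gamma_I(\xi)\ge c|\xi-v_I|^2$ near $v_I$.

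For the field we use the identity $\spp[Z]-\xi\se[Z]=-Z_2\cD Z+\xi\sll[Z]$. It gives
$$
B_\chi[Z]=\int\Big(\chi\,\se[Z]-Z_2\na\chi\cdot\cD Z+h\,\sll[Z]\Big)dx+o(1),\qquad h=\xi\cdot\na\chi .
$$
The second term is $O(\delta D^{1/2})$. The average of the third term over $[T,2T]$ is $o(1)$. Indeed, $\dot Z=A_0Z-R$ and $\|R\|\to0$, so that
$$
\frac d{dt}\int hZ_1Z_2\,dx=2\int h\,\sll[Z]\,dx+o(1).
$$
Thus, for $T_n\le T\le s_n/2$,
\begin{equation}\label{Cc}
\ov\cQ(T)-\ov{\tilde Q}(T)=\ov{\textstyle\int\chi\,\se[Z]dx}\,(T)+\sum_I\ov{\Gamma_I(\xi_I)}(T)+O\big(\delta\ov D(T)^{1/2}\big)+o(1).
\end{equation}
At $T=T_n$ this shows, by (\ref{start}) and (\ref{osc}), that $\ov{\tilde Q}(T_n)\to\cQ^*-\int\chi\,d\nu$. Now (\ref{B}) and (\ref{Cc}) imply that for large $n$ and $T_n\le T\le s_n/2$,
\begin{equation}\label{Dd}
\ov\cQ(T)\ge\cQ^*-\ve\delta^2+c\sum_I\ov{|\xi_I-v_I|^2}(T)-C\delta\ov D(T)^{1/2}.
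\end{equation}

\step{iv} Fix a large integer $l=l(\delta)$. Let $n$ be large and $2^lT_n\le T\le s_n/2$. By (\ref{A}) and the boundedness of $\cQ$, the integral of $D\,dt/t$ over $[2^{-l}T,T]$ is at most $C$. Hence this interval contains an interval $[T',2T']$ with $\ov D(T')\le C/l\le\ve^2\delta^2$. By (\ref{Dd}), $\cQ(t_1)\ge\cQ^*-C\ve\delta^2$ at some point $t_1\in[T',2T']$. We apply (\ref{A}) on $[t_1,2T]$ and use $\cQ\le\cQ^*+o(1)$. This gives
\begin{equation}\label{Dsmall}
\ov D(T)\le C\ve\delta^2 .
\end{equation}
Substituting this in (\ref{Dd}), we get $\ov{|\xi_I-v_I|^2}(T)\le C\ve^{1/2}\delta^2$. Together with (\ref{osc}) this yields
$$
|\xi_I(2T)-v_I|\le C\ve^{1/4}\delta<\delta
$$
if $\delta$ is small. If $s_n$ were finite, the choice $T=s_n/2$ would contradict the definition of $s_n$. So $s_n=\infty$ for large $n$, and (\ref{Dsmall}) holds for all large $T$. Since $\delta$ is arbitrarily small, the proposition follows.
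\end{proof}

\section{Soliton Asymptotics}

Here we finish the proof of Theorem \ref{main}, assuming Theorem \ref{liou}.

Let $\Omega$ be a compact subset of the open unit ball which contains none of the $v_I$. Choose $\delta$ in (\ref{chi}) so small that $\tilde\phi''=\Id$ on $\Omega$. For large $t$ all $K_j$ in the identity (\ref{vir}) for $\tilde\phi$ vanish. Since $Q_{\tilde\phi}$ is bounded, we obtain
\begin{equation}\label{prop}
\int_1^\infty\frac{dt}t\int_{x/t\in\Omega}\big(|\cD F|^2+|\cD r|^2\big)dx<\infty .
\end{equation}
For the term with $r$ we have also used (\ref{propf}) and the rapid decay of $S$ away from the particles.

\medskip\noindent{\bf Energy outside the cones.}
Let $\phi\ge0$ be smooth, equal to zero near each $v_I$, and equal to one outside small neighborhoods of these points. Let $B(t)[\cdot,\cdot]$ be the symmetric bilinear form of $B_\phi(t)$. On the set where $\phi(x/t)\ne0$, the energy norm of the source $R$ in (\ref{r}) is $O(t^{-\infty})$. Apply the polarized form of (\ref{virf}) together with (\ref{propf}) and (\ref{prop}). For all free waves $G,G'$ and all $t'\ge t$ we get
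\begin{align}
|B(t')[r,G]-B(t)[r,G]|&\le\eta(t)\|G\|,\label{c1}\\
|B(t')[G',G]-B(t)[G',G]|&\le\eta_G(t)\|G'\|,\label{c2}
\end{align}
where $\eta(t)$ and $\eta_G(t)$ tend to zero as $t\to\infty$.

In (\ref{c2}) take $G'(s)=W_0(s-t')r(t')$. By (\ref{r}), $G'(t)\rightharpoonup0$ as $t'\to\infty$ with $t$ fixed. Hence $\limsup_{t'\to\infty}|B(t')[r,G]|\le C\eta_G(t)$ for every $t$, so this limit is zero. Now (\ref{c1}) gives $|B(t)[r,G]|\le\eta(t)\|G\|$ for all free waves $G$. Choosing $G$ with $G(t)=r(t)$, we find that $B_\phi(t)[r(t)]\to0$. Finally,
$$
\frac d{dt}\int t\phi(x/t)\,\se[r]\,dx=B_\phi(t)[r]+o(1)\to0 .
$$
Therefore $\int\phi(x/t)\se[r]dx\to0$. This proves the second relation in (\ref{rem}).

\medskip\noindent{\bf Global energy norm.}
By (\ref{r}), $r(t)=W_0(t)r(0)-\int_0^tW_0(t-s)R(s)ds$. Take the scalar product with $r(t)$. The first term contributes $o(1)$ by the weak convergence in (\ref{r}). In the second term we use the integral representation in (\ref{r}). This gives
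\begin{equation}\label{dd}
\|r(t)\|^2\le o(1)+\int_0^t\int_t^\infty|\langle R(s'),W_0(s'-s)R(s)\rangle|\,ds'ds .
\end{equation}
Let $a=\sum_j|\ddot q_j|$. By (\ref{disp}), the integrand is at most $Ca(s)a(s')(1+s'-s)^{-d/2}$.

If $d\ge5$, the double integral is at most $C\sup_{s'\ge t}a(s')$, which tends to zero. If $a\in L^p$ with $p<4$, it is at most $C\|a\|_{L^p}\|a\|_{L^p(t,\infty)}$ by H\"older's inequality, and again it tends to zero.

Suppose that the trajectories are bounded. The Fourier transform of $\pa_{v_i}F_v$ is $k_i$ times a Schwartz function. Hence the scalar product in (\ref{dd}) is a finite sum of terms
$$
a(s)a(s')\int e^{\pm i\omega(k)(s'-s)}k_ih(k)\,dk,\qquad\omega=\sqrt{k^2+m^2},
$$
where $h$ stays in a bounded subset of the Schwartz space. Since $k_i=\omega\,\pa_i\omega$, one integration by parts improves the decay to $(1+s'-s)^{-1-d/2}$. We then argue as for $d\ge5$.

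Thus $\|r(t)\|\to0$ in all cases listed in Theorem \ref{main} iv).

\medskip\noindent{\bf Convergence of the velocities.}
Assume that $\|r(t)\|\to0$. Take a smooth $\phi$ with compact support in the open unit ball such that $\phi=1-v_I\cdot\xi$ near each $v_I$. By Lemma \ref{lvir}, (\ref{propf}) and (\ref{prop}), both $Q_\phi$ and $B_\phi[W_0(t)\Psi_+]$ have limits. By (\ref{Qas}), the function
$$
\sum_I\big(E_I(u_I)-v_I\cdot P_I(u_I)+L_I(v_I)\big)=\sum_I\big(L_I(v_I)-L_I(u_I)-\na L_I(u_I)\cdot(v_I-u_I)\big)
$$
also has a limit. By Lemma \ref{lE} i), this function is comparable to $\sum_I|u_I-v_I|^2$. So the limit is zero by (\ref{vel}). Hence $u_I\to v_I$, and (\ref{full}) follows. \qed

\section{Analytic Continuation on the Mass Shell}

It remains to prove Theorem \ref{liou}. Let $q_j$, $j\in\cN$, be a radiationless solution. The equality of the two fields means that $\int_\R W_0(-t)\sum_jJ_j(t)\,dt=0$. Take the scalar product with a Schwartz function $G$. We obtain
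\begin{equation}\label{star}
\sum_je_j\int_\R u(t,q_j(t))\,dt=0
\end{equation}
for $u=\rho*(W_0(t)G)_2$. By (\ref{W}), it follows that (\ref{star}) holds for every complex solution of $(\Box+m^2)u=0$ whose Cauchy data have Fourier transforms in $C_0^\infty(\{|k|>k_*\})$. In this section and the next we use only (\ref{star}), and not the equations of motion.

Choose any orthonormal coordinates $x=(x_1,y)$, $y\in\R^{d-1}$, and put $s=t-x_1$, $\sigma=t+x_1$. Each curve can be parametrized by $s\in\R$. Let $\sigma_j(s)$ and $y_j(s)$ be its other coordinates, and let $w_j(s)=e_j\,dt/ds$. For some $b\ge1$,
$$
0<w_j(s)\le b,\qquad|\sigma_j(s)|+|y_j(s)|\le b(1+|s|).
$$

\begin{lemma}\label{lent}
Let $\kappa\in\C^{d-1}$ and $\kappa\cdot\kappa=-m^2$. Then $f_\kappa(s)=\sum_jw_j(s)e^{i\kappa\cdot y_j(s)}$ extends to an entire function of $s$, and
\begin{equation}\label{type}
|f_\kappa(s)|\le Ce^{C(1+|\kappa|)(1+|s|)},\qquad s\in\C,
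\end{equation}
where $C$ does not depend on $\kappa$.
\end{lemma}

\begin{proof}
\step{i} For arbitrary $\kappa\in\C^{d-1}$ and $\lambda\ne0$ set
$$
\Theta=\lambda s+\frac\mu\lambda\,\sigma+\kappa\cdot y,\qquad\mu=\frac{m^2+\kappa\cdot\kappa}4 .
$$
Then $e^{i\Theta}$ solves the free Klein-Gordon equation. Let $\Theta_j(s)$ be the restriction of $\Theta$ to the $j$-th curve, and define
$$
\cL_\pm(\lambda,\kappa)=\sum_j\int_0^{\pm\infty}e^{i\Theta_j(s)}w_j(s)\,ds .
$$
Let $K\ge1+m+k_*$, $|\kappa|\le K$, and $|\lambda|>\lambda_0:=4bK$. Then
\begin{equation}\label{mu}
|\mu/\lambda|\le K/(8b),\qquad|\mu/\lambda^2|\le1/(32b^2).
\end{equation}
We claim that $\im\Theta_j\ge\frac12s\im\lambda-2bK$ in two cases:

(a) $\kappa$ is real and $s\im\lambda\ge0$;

(b) $\kappa$ is complex, $s\ge0$, and $\im\lambda>\lambda_0$.

\noindent
In case (a) this follows from (\ref{mu}) and the formula $\im\Theta_j=(s-\mu\sigma_j/|\lambda|^2)\im\lambda$. In case (b) it follows from $|\Theta_j-\lambda s|\le2bK(1+s)$.

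Consequently, for real $\kappa$ the functions $\cL_\pm$ are holomorphic in $\lambda$ in the domains $|\lambda|>\lambda_0$, $\pm\im\lambda>0$. Also, $\cL_+$ is holomorphic in $(\lambda,\kappa)$ for $\im\lambda>\lambda_0$, $|\kappa|<K$. In both cases
\begin{equation}\label{Lb}
|\cL_\pm|\le CA/|\im\lambda|,\qquad A:=e^{2bK}.
\end{equation}

\step{ii} Let $\kappa$ be real, and let $\alpha\in C_0^\infty(\{\lambda\in\R:|\lambda|>\lambda_0\})$. By (\ref{mu}), $|\pa_\lambda\Theta_j|\ge|s|/2-1$, while the higher $\lambda$-derivatives are $O(1+|s|)$. Integration by parts shows that $\int\alpha(\lambda)e^{i\Theta_j}d\lambda$ decays rapidly in $s$, uniformly in $\kappa$. The decay remains uniform if $\lambda$ in $\Theta_j$ is shifted to $\lambda\pm i\epsilon$, for $\pm s\ge0$. Hence
\begin{equation}\label{jump}
\int\alpha(\lambda)\big(\cL_+(\lambda+i0,\kappa)-\cL_-(\lambda-i0,\kappa)\big)d\lambda=\sum_j\int_\R w_j(s)\int\alpha(\lambda)e^{i\Theta_j}d\lambda\,ds,
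\end{equation}
and the right hand side is continuous in $\kappa$.

For $\beta\in C_0^\infty(\{|\kappa|<K\})$ the wave $u=\iint\alpha(\lambda)\beta(\kappa)e^{i\Theta}d\lambda\,d\kappa$ is allowed in (\ref{star}). Indeed, its frequencies satisfy $|\lambda+\mu/\lambda|>\lambda_0$. Also, the wave vector $(\mu/\lambda-\lambda,\kappa)$ depends diffeomorphically on $(\lambda,\kappa)$ for each sign of $\lambda$. So (\ref{jump}) vanishes for each real $\kappa$ with $|\kappa|<K$.

By Painlev\'e's theorem for distributional boundary values, $\cL_+$ and $\cL_-$ are parts of one function $\cL$, holomorphic for $|\lambda|>\lambda_0$. Apply the mean value inequality to the subharmonic function $|\cL|^{1/2}$ on the disc with center $\lambda$ and radius $|\lambda|/2$. By (\ref{Lb}) we get $|\cL|\le CA/|\lambda|$ for $|\lambda|>2\lambda_0$. In particular, $\cL$ is holomorphic at $\lambda=\infty$.

\step{iii} We pass to complex $\kappa$ by Bernstein's classical argument for separately analytic functions. Put $\tau=1/\lambda$, $\epsilon=1/(2\lambda_0)$, and $\tau_0=-i\epsilon/4$. The half-plane $\im\lambda>4\lambda_0$ becomes the disc $|\tau-\tau_0|<\epsilon/4$. In this disc
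$$
\cL_+=\sum_{l\ge0}a_l(\kappa)(\tau-\tau_0)^l,
$$
where the $a_l$ are holomorphic for $|\kappa|<K$. By (\ref{Lb}), $|a_l|\le CA(4/\epsilon)^l$. For real $\kappa$, Step ii) provides a bounded extension to the disc $|\tau|<\epsilon$, and so $|a_l|\le CA(4/(3\epsilon))^l$.

Let $\kappa=\kappa'+i\kappa''$ with $\kappa''\ne0$ and $|\kappa|\le c_0K$. Apply the two constants theorem to $z\mapsto a_l(\kappa'+z\kappa''/|\kappa''|)$ in the half-disc $|z|<K/2$, $\im z>0$. If $c_0>0$ is a small absolute constant, the harmonic measure of the arc at the point $z=i|\kappa''|$ is at most $1/3$. Hence
$$
|a_l(\kappa)|\le CA\big(3^{1/3}\cdot4/(3\epsilon)\big)^l\le CA(2/\epsilon)^l .
$$
So the series converges in the disc $|\tau|\le\epsilon/8$, and its sum is bounded there by $CA$. The sum vanishes at $\tau=0$ by (\ref{Lb}). Thus, for $|\kappa|\le c_0K$ and $\im\lambda>16\lambda_0$,
\begin{equation}\label{Laur}
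\cL_+(\lambda,\kappa)=\sum_{l\ge0}c_l\lambda^{-l-1},\qquad|c_l|\le CA(16\lambda_0)^{l+1}.
\end{equation}

\step{iv} Now let $\kappa\cdot\kappa=-m^2$, and take $K=1+m+k_*+|\kappa|/c_0$. Then $\mu=0$, so that $\cL_+=\int_0^\infty e^{i\lambda s}f_\kappa(s)ds$. By (\ref{Laur}) and the uniqueness of the Laplace transform,
$$
f_\kappa(s)=\sum_{l\ge0}(-i)^{l+1}c_l\,s^l/l!,\qquad s\ge0 .
$$
The series is entire and satisfies (\ref{type}). Condition (\ref{star}) is invariant under time translations. Hence $f_\kappa$ is the restriction of an entire function on every half-line $[s_0,\infty)$, and these entire functions must coincide.
\end{proof}

\section{Algebraicity of the Trajectories}

We use standard properties of semialgebraic functions of one variable \cite{BCR}. Sums, compositions and inverses of such functions are semialgebraic. For large values of the argument, such a function is constant or strictly monotone, and it is given by a convergent Puiseux series.

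\begin{pro}\label{palg}
i) For large $t$, each $q_j(t)$ is given by a convergent series in descending powers of $t^{1/n}$, for some integer $n\ge1$.

ii) If all $q_j$ are affine for large $t$, then they are affine on $\R$.
\end{pro}

\begin{proof}
Take two coordinates $y^1,y^2$ of $y$; this is possible since $d\ge3$. Put $a_j=\frac m2(y_j^1+iy_j^2)$. For $\zeta\in\C\setminus\{0\}$ the vector $\kappa$ defined by $i\kappa=\frac m2(\zeta+\zeta^{-1},i(\zeta-\zeta^{-1}),0,\dots,0)$ satisfies $\kappa\cdot\kappa=-m^2$. So by Lemma \ref{lent} the function
\begin{equation}\label{fz}
f(\zeta,s)=\sum_jw_j(s)\exp\big(\zeta a_j(s)+\ov{a_j(s)}/\zeta\big),\qquad s\in\R,
\end{equation}
extends to an entire function of $s$, and
\begin{equation}\label{fb}
|f(\zeta,s)|\le C\exp\big(C(|\zeta|+|\zeta|^{-1})(1+|s|)\big).
\end{equation}
It is holomorphic in $\zeta$ for real $s$. By (\ref{fb}) and Vitali's theorem, it is holomorphic in both variables.

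We shall use the following observation. Consider a finite sum $\sum_\nu p_\nu(\zeta)e^{\zeta\alpha_\nu+\beta_\nu/\zeta}$ with distinct $\alpha_\nu$ and nonzero Laurent polynomials $p_\nu$. A term with maximal $|\alpha_\nu|$ dominates the others as $\zeta\to\infty$ along the ray on which $\zeta\alpha_\nu\ge0$. Hence the sum is not identically zero, and its exponential type at $\zeta=\infty$ equals $\max|\alpha_\nu|$.

\step{i} Let $n=|\cN|$. Consider the functions $\zeta^k\pa_\zeta^lf$ with $0\le k\le2n^2$ and $0\le l\le n$. For real $s$, they lie in the span of the exponentials in (\ref{fz}) multiplied by $\zeta^{-2n},\dots,\zeta^{2n^2}$. This span has dimension at most $n(2n^2+2n+1)$, which is less than the number $(n+1)(2n^2+1)$ of our functions. So they are linearly dependent.

Form the matrix of their Taylor coefficients at $\zeta=1$. Its entries are entire in $s$. Its maximal minors vanish for real $s$, and hence identically. Therefore
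$$
\sum_{k,l}c_{kl}(s)\,\zeta^k\pa_\zeta^lf(\zeta,s)=0
$$
with entire functions $c_{kl}$, not all identically zero. Since $w_j>0$, the observation above shows that for real $s$ each exponential in (\ref{fz}) satisfies this differential equation. Let $k_0$ be the largest $k$ such that some $c_{kl}\not\equiv0$. Letting $\zeta\to\infty$, we find that $\sum_lc_{k_0l}(s)a_j(s)^l=0$. Multiply this polynomial by the one with the coefficients $\ov{c_{k_0l}(\ov s)}$. We obtain a nonzero polynomial $\mathcal A(s,a)$ in $a$, with entire coefficients, whose roots for real $s$ include all $a_j(s)$ and $\ov{a_j(s)}$.

\step{ii} Outside a discrete set $\Sigma\subset\C$, the distinct roots of $\mathcal A$ are locally holomorphic and do not meet. They can be continued along every path in $\C\setminus\Sigma$. On an interval of $\R\setminus\Sigma$, each of the continuous functions $a_j$, $\ov a_j$ coincides with one of these branches. Collecting equal terms, we write on this interval
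\begin{equation}\label{fz2}
f(\zeta,s)=\sum_\nu\omega_\nu(s)\exp\big(\zeta\alpha_\nu(s)+\beta_\nu(s)/\zeta\big).
\end{equation}
Here $\omega_\nu>0$, the $\alpha_\nu$ and $\beta_\nu$ are branches, and the $\alpha_\nu$ are distinct.

Continue the branches along any path in $\C\setminus\Sigma$. The exponentials in (\ref{fz2}) remain linearly independent. The condition that $f(\cdot,s)$ lies in their span is the vanishing of certain minors, so it persists. Thus (\ref{fz2}) holds near the whole path, with holomorphic $\omega_\nu\not\equiv0$. At the points where all $\omega_\nu\ne0$, the observation above and (\ref{fb}) give
$$
|\alpha_\nu(s)|\le C(1+|s|).
$$
By continuity, this bound holds for every continuation of $\alpha_\nu$.

The elementary symmetric functions of the finitely many continuations of $\alpha_\nu$ are single valued and holomorphic in $\C\setminus\Sigma$. They are polynomially bounded, so they are polynomials. The roots of $\mathcal A$ form finitely many orbits under continuation. Hence one polynomial in $(s,a)$, monic in $a$, vanishes at all points $(s,a_j(s))$, $s\in\R$. Since $a_j$ is continuous, it is semialgebraic. The coordinates $y^1,y^2$ were arbitrary, so $y_j$ is a semialgebraic function of $s$.

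\step{iii} Fix $j$ and Cartesian coordinates $x_1,\dots,x_d$. The direction of the first axis above was arbitrary. So along the $j$-th curve, $x_l$ is a semialgebraic function of $t-x_i$, and also of $t+x_i$, whenever $i\ne l$. If all coordinates are constant for large $t$, statement i) is clear. Otherwise some $x_l$ is strictly monotone for large $t$. Then $t\pm x_i$ are semialgebraic functions of $x_l$ for all $i\ne l$. Hence $q_j$ is a semialgebraic function of $t$ for large $t$. This proves i).

\step{iv} Suppose that each curve coincides with a straight line for large $t$. The sum (\ref{fz}) formed with these lines is entire in $s$, and it equals $f$ for large $s$. So it equals $f$ for all $s$. Since $w_j>0$, each $a_j(s)$ equals, at every real $s$, one of finitely many affine functions. A $C^1$ function with this property is affine. Thus $y_j(s)$ is affine on $\R$.

The map $(t,x)\mapsto(s,y)$ is the projection along the null vector $(1,1,0,\dots,0)$. So the $j$-th curve lies in the plane spanned by its final straight line and this null vector. The null direction is arbitrary, and the intersection of all these planes is the line itself. This proves ii).
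\end{proof}

\begin{remark}\label{rhyp}
Condition (\ref{star}) alone does not force the curves to be straight. Let two equal charges move along the $x_1$-axis by the law $x_1=\pm\sqrt{1+v^2t^2}$, where $0<v<1$. The function $\cos(k_1\sqrt{1+v^2t^2})$ is bounded on $\R$ and entire in $t$, of exponential type $v|k_1|$. Hence the Fourier transform of the source is supported in the set $|\omega|\le v|k_1|$, which does not meet the mass shell.
\end{remark}

\section{Radiationless Solutions}

Here we prove Theorem \ref{liou}. By Proposition \ref{palg} i) and the bound on the velocities, the limits $v_j=\lim_{t\to+\infty}\dot q_j$ exist, and $\pa_t^l\dot q_j=O(t^{-l})$. Each difference $q_i-q_j$ either converges or grows at least like a positive power of $t$. We divide $\cN$ into groups, putting $i$ and $j$ in one group if $q_i-q_j$ converges.

\step{i} We first expand the advanced field. The operator $A_v=A_0+v\cdot\na$ has a symbol with determinant $\Lambda_v(k)$. So it is invertible on the Schwartz space, and the inverse depends smoothly on $v$. For fixed $j$ and large $t$ define
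$$
G_0(t)=e_jF_{\dot q_j(t)},\qquad G_{l+1}(t)=A_{\dot q_j(t)}^{-1}\pa_tG_l(t).
$$
By induction, $\pa_t^iG_l=O(t^{-l-i})$ in the Schwartz space. By (\ref{stat}), the sum $\sum_{l\le n}G_l(t,x-q_j)$ solves the field equation with the source $J_j+(\pa_tG_n)(t,x-q_j)$. Arguing as in (\ref{adv}), we obtain for every $n\ge1$
$$
\Big\|F_j^+(t)-\sum_{l\le n}G_l(t,\cdot-q_j(t))\Big\|=O(t^{-n}).
$$
This has two consequences. First, $F_j^+-e_jF_{v_j}(\cdot-q_j)\to0$ in $\cF$. Second, the force exerted by $F_j^+$ on a particle of another group is $O(t^{-\infty})$.

\step{ii} Let $I$ be a group and $v$ its limit velocity. Let $x_j$, $j\in I$, be the limit positions relative to one particle of $I$. Since $\dot p_j\to0$, the equations of motion give
$$
\sum_{i\in I}e_i\na U_v(x_j-x_i)=0,\qquad j\in I .
$$
Multiply by $e_jx_j$ and sum over $j$. We obtain $\sum_{i<j}e_ie_j(x_j-x_i)\cdot\na U_v(x_j-x_i)=0$. By Lemma \ref{lU} i), all the $x_j$ coincide.

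Consider the state formed by the particles of $I$ and the field $\sum_{j\in I}F_j^+$. It satisfies the system (\ref{sys}) for these particles, with additional forces $f_j=O(t^{-\infty})$ in the equations for $p_j$. Therefore
$$
\frac d{dt}(\cH_I-v\cdot\cP_I)=\sum_{j\in I}(\dot q_j-v)\cdot f_j=O(t^{-\infty}).
$$
Up to translations, this state converges in the energy norm to a soliton of $I$. So $\cH_I-v\cdot\cP_I\to E_I(v)-v\cdot P_I(v)=-L_I(v)$. Now (\ref{coer}) shows that $\dot q_j-v=O(t^{-\infty})$. A convergent Puiseux series with this property is zero. Thus all $q_j$ are affine for large $t$, and by Proposition \ref{palg} ii) they are affine on $\R$.

\step{iii} Now two particles belong to one group exactly when their velocities are equal, and then they coincide by Step ii). So the groups move along lines $X_I=x_I+v_It$ with distinct $v_I$. By (\ref{adv}), $F_j^+=S_j$. The equations of motion become
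\begin{equation}\label{lines}
\sum_{I'}e_{I'}\na U_{v_{I'}}\big(X_I(t)-X_{I'}(t)\big)=0\qquad\mbox{for all }I\mbox{ and }t\in\R .
\end{equation}
Suppose that there are at least two groups. The term $I'=I$ vanishes. Integrate (\ref{lines}) in $t$, multiply by $e_Ix_I$, and sum over $I$. By the symmetry in Lemma \ref{lU} ii),
$$
\sum_{I\ne I'}e_Ie_{I'}(x_I-x_{I'})\cdot\na U_{v_I,v_{I'}}(x_I-x_{I'})=0 .
$$
By the same lemma, each $x_I-x_{I'}$ is a multiple of $v_I-v_{I'}$. This means that any two of the lines meet in space-time. Hence either all the lines lie in one two-dimensional plane, or all of them pass through one point.

In the first case, for large $t$ the points $X_I(t)$ are distinct and collinear. For an extreme one, all the vectors $X_I-X_{I'}$ with $I'\ne I$ are positive multiples of one vector $z$. The scalar product of (\ref{lines}) with $z$ is then negative by Lemma \ref{lU} i), a contradiction.

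In the second case, differentiate (\ref{lines}) at the time when the lines meet. We get
$$
\sum_{I'}e_{I'}U_{v_{I'}}''(0)(v_I-v_{I'})=0\qquad\mbox{for all }I .
$$
Subtracting two of these equations, we see that the matrix $\sum_{I'}e_{I'}U''_{v_{I'}}(0)$ annihilates a nonzero difference of velocities. This is impossible, since the matrix is negative definite.

So there is only one group. This proves Theorem \ref{liou}, and with it Theorem \ref{main}. \qed

\appendix
\section{Appendix: Energy and Momentum of Solitons}

Here we prove Lemma \ref{lE}. With the unitary Fourier transform, $U_v(0)=\int|\hat\rho|^2\Lambda_v(k)^{-1}dk$. This function of $v$ is radial. It is convex because $1/\Lambda_v(k)$ is convex in $v$. The Hessian of $-\sqrt{1-v^2}$ is at least $\Id$, so $L_I''\ge M_I\Id$. By the Parseval identity,
\begin{align*}
P_I&=\frac{M_Iv}{\sqrt{1-v^2}}+e_I^2\int\frac{(kv)k\,|\hat\rho|^2}{\Lambda_v(k)^2}dk,\\
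E_I&=\frac{M_I}{\sqrt{1-v^2}}+e_I^2\int\Big(\frac{(kv)^2}{\Lambda_v(k)^2}-\frac1{2\Lambda_v(k)}\Big)|\hat\rho|^2dk .
\end{align*}
These expressions equal $\na L_I$ and $v\cdot\na L_I-L_I$. This proves i).

To prove ii) we complete the squares, as in the orbital stability argument of \cite{KS}. With $\varrho=\sum_I\varrho_j$,
$$
\cH_I-v\cdot\cP_I=\sum_{j\in I}\Big(\sqrt{M_j^2+p_j^2}-v\cdot p_j\Big)+\frac12\int\Big((\pi+v\cdot\na\psi)^2+\psi\Lambda_v\psi+2\varrho\psi\Big)dx .
$$
The field part is at least
$$
-\frac12\int\varrho\,\Lambda_v^{-1}\varrho\,dx=-\frac12\sum_{i,j\in I}e_ie_jU_v(q_i-q_j)\ge-\frac12e_I^2U_v(0),
$$
since $\hat U_v\ge0$. For the particles put $\ell(v)=-M_j\sqrt{1-v^2}$, so that $p_j=\na\ell(\dot q_j)$. Then
$$
\sqrt{M_j^2+p_j^2}-v\cdot p_j+\ell(v)=\ell(v)-\ell(\dot q_j)-\na\ell(\dot q_j)\cdot(v-\dot q_j)\ge\tfrac12M_j|\dot q_j-v|^2 .
$$
Adding these bounds gives (\ref{coer}).

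For iii), note that $P_I(u)$ is a multiple of $u$ with a coefficient depending only on $|u|$. So for fixed $|u|$ and $|\xi|$, both sides of (\ref{mono}) are affine functions of $u\cdot\xi$. Hence it suffices to consider collinear $u$ and $\xi$, which we regard as numbers in $(-1,1)$. Then (\ref{mono}) follows from
$$
\frac d{du}\big(P_I(u)-\xi E_I(u)\big)=(1-\xi u)L_I''(u)\ge(1-|\xi|)M_I .
$$

\section{Appendix: Monotonicity of the Potential}

Here we prove Lemma \ref{lU}. The function $U_v$ is even, and $-U_v''(0)=\int k\otimes k\,|\hat\rho|^2\Lambda_v(k)^{-1}dk$ is positive definite. The Fourier transform of $U_{v,v'}$ is supported on the hyperplane $k\cdot(v-v')=0$. There $\Lambda_v(k)=\Lambda_{v'}(k)$, so $U_{v,v'}=U_{v',v}$.

Let $1_s$ be the indicator of the ball $|x|<s$. By (\ref{ro}),
$$
\rho=\int_0^\infty1_s\,|\rho_1'(s)|\,ds,\qquad\frac1{\Lambda_v(k)}=\int_0^\infty e^{-\tau m^2}e^{-\tau(k^2-(kv)^2)}d\tau .
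$$
Hence $U_v$ is the integral, with respect to a finite positive measure, of the functions $h=1_s*1_{s'}*\gamma$, where $\gamma$ is a centered Gaussian probability density. The gradients of these functions, and of their integrals along $v-v'$, are uniformly bounded. So we may differentiate under the integral.

By Pr\'ekopa's theorem \cite{Pre}, convolutions and marginals of log-concave functions are log-concave. Thus each $h$ is even, positive, real analytic and log-concave, and it vanishes at infinity. For $x\ne0$ the function $\lambda\mapsto\log h(\lambda x)$ is therefore even, concave, analytic and not constant. Its derivative is negative for $\lambda>0$. So $x\cdot\na h(x)<0$, which proves i).

The function $\int h(x+t(v-v'))dt$ is constant in the direction $v-v'$. On the orthogonal hyperplane it has all the properties of $h$ listed above. The same argument then proves ii).

\end{document}
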